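# Congruence Lattices of Finite Algebras That Are Not Intervals in Subgroup Lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every interval in the subgroup lattice of a finite group is the congruence lattice of a finite algebra. We prove that the converse is false. For all sufficiently large $n$, the fourth lexicographic power of the Boolean lattice with $n$ atoms is the congruence lattice of a finite algebra, but is not an interval in the subgroup lattice of any finite group. We also show that the class of such intervals is not closed under taking the union of a filter and an ideal. The proofs use the classification of finite simple groups.

## 1 Introduction

### 1.1 Motivation and problem statement

Following DeMeo [6], let $\mathscr L_3$ be the class of lattices isomorphic to congruence lattices of finite algebras. Let $\mathscr L_4$ be the class of lattices isomorphic to intervals $[H,G]$ in subgroup lattices of finite groups. Members of $\mathscr L_3$ are called *representable*, and members of $\mathscr L_4$ are called *group representable*. The $G$-set $G/H$ has congruence lattice $[H,G]$, so $\mathscr L_4\subseteq\mathscr L_3$.

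In 1980 Pálfy and Pudlák [18] proved that if either class contains all finite lattices, then so does the other. Their theorem does not compare the classes one lattice at a time, and it leaves a basic question open: *is $\mathscr L_3=\mathscr L_4$?* If so, group actions would account for every shape that the congruence lattice of a finite algebra can have. This is Question 4 of [6, Chapter 8].

### 1.2 Overview of known results

Pudlák and Tůma [19] proved that a finite lattice is representable if it has as many join irreducible elements as its congruence lattice. Snow [23] found several operations that preserve representability. One of them is passing to a sublattice that is the union of a filter and an ideal. Question 5 of [6] asks whether this operation preserves group representability.

On the group side, Baddeley and Lucchini [2], Börner [3] and Aschbacher [1] reduced various representation questions to almost simple groups and twisted wreath products. Pálfy [17] surveys this work. Two recent preprints of OpenAI [15, 16] show that some finite lattices are not representable, and that membership in each of the two classes is undecidable. Those results do not separate the classes.

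### 1.3 New results

Let $B_n$ be the lattice of subsets of $[n]=\{1,\dots,n\}$. The *lexicographic product* $P\circ Q$ is the set $P\times Q$, with $(p,q)\le(p',q')$ if $p<p'$, or if $p=p'$ and $q\le q'$.

**Theorem 1.1.** *For all sufficiently large $n$, the lattice $B_n\circ B_n\circ B_n\circ B_n$ is representable but not group representable. Hence $\mathscr L_3\ne\mathscr L_4$.*

**Theorem 1.2.** *There are $L\in\mathscr L_4$ and $\alpha,\beta\in L$ such that $\{x\in L: x\ge\alpha\text{ or }x\le\beta\}\notin\mathscr L_4$.*

By [18], Theorem 1.1 also implies the negative solution of the finite lattice representation problem. We do not compute how large $n$ must be.

We use no result of [15, 16], but our proof shares its outline with [15]. Both separate a product case from a subdirect case, and both finish by extending a homomorphism across a Boolean family of subgroups. Both also rely on [11], [12] and Seitz's work on irreducible subgroups.

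The additional difficulty here is that the lattice must remain representable, so we cannot freely attach test configurations to it. We only replace points of a Boolean lattice by intervals. This forces a strong restriction on normalizers, Lemma 2.2(iv), which drives our analysis of almost simple groups.

All groups other than algebraic groups are finite. We write $K^{(\infty)}$ for the last term of the derived series of $K$. A number is *bounded* if it is bounded by an absolute constant. The published results (A1)–(A10) that we use are stated in the appendix.

## 2 Inflated cubes

### 2.1 Definitions

An *inflated cube of rank $n$*, or simply a *cube*, is a finite lattice partitioned into intervals $[x_I,y_I]$, $I\subseteq[n]$, called *blocks*, such that:

1. for $I\ne J$, an element of block $I$ is below an element of block $J$ if and only if $I\subset J$;
2. the blocks $\emptyset$ and $[n]$ have one element, and every other block, called *inner*, has at least two.

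We write $j$ for $\{j\}$. Elements of incomparable blocks $I$ and $J$ have join $x_{I\cup J}$ and meet $y_{I\cap J}$. The coatoms are the elements $y_{[n]\setminus j}$, and the meet of two coatoms is covered by neither. For $I\subsetneq J$, the *subcube* $[y_I,x_J]$ is a cube of rank $|J\setminus I|$. The dual of a cube is a cube.

Call a lattice *solvable* if it is isomorphic to an interval $[K,KN]$, where $N$ is a solvable group normalized by $K$. Every interval of a solvable lattice is solvable.

A *heavy pentagon* consists of elements $a<b$ and $z$ such that $a\vee z=b\vee z$, $a\wedge z=b\wedge z$, and $[a,b]$ is not solvable. A lattice is *$c$-rich* if both it and its dual have a chain $u_0<\dots<u_c$ with a heavy pentagon in each $[u_{i-1},u_i]$. A *$c$-rich cube* is a cube whose inner blocks are all $c$-rich.

Both theorems follow from the next one, whose proof is completed in Section 6.

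**Theorem 2.1.** *There is a constant $c$ such that no $c$-rich cube of rank at least $c$ is group representable.*

### 2.2 Dedekind's rule

Suppose $[H,G]$ is a cube of rank $n\ge2$. Write its blocks as $[X_J,Y_J]$, and let $C_J$ be the core of $H$ in $X_J$. The first two parts of the next lemma adapt a standard argument; compare [3] and [6, §5.4].

**Lemma 2.2.**

1. *If $X_J$ normalizes $Q\le G$ and $Q\not\le H$, then $X_J\le HQ$.*
2. *For $|J|\ge2$ there is a perfect subgroup $D_J\trianglelefteq X_J$, with $X_J=HD_J$, such that every subgroup normalized by $X_J$ lies in $H$ or contains $D_J$.*
3. *$D_{I\cup J}=\langle D_I,D_J\rangle$ whenever $|I|,|J|\ge2$.*
4. *Suppose $H$ normalizes $Q\not\le H$, and $Q$ is not normal in $G$. Then there is $j$ such that $X_j$ does not normalize $Q$, and*
$$N_G(Q_0)\le\langle Q_0,X_j\rangle$$
*for every $H$-invariant $Q_0\le Q$ with $Q_0\not\le H$.*

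We refer to these statements as (i)–(iv), and we call the $j$ in (iv) an *index for $Q$*.

*Proof.* (i) Let $HQ$ lie in block $I\neq\emptyset$, and suppose $j\in J\setminus I$. Then $X_jQ=X_{I\cup j}\ge Y_j$, while $Y_j\cap Q\le Y_j\cap HQ=H$. Dedekind's rule gives $Y_j=X_j(Y_j\cap Q)=X_j$, a contradiction.

(ii) Let $N_1,N_2$ be normal subgroups of $X_J$ not contained in $H$. Both supplement $H$, by (i). Suppose the commutator $C=[N_1,N_2]$ lies in $H$, and take $j\in J$. Then $(X_j\cap N_1)C$ is normalized by $HN_2=X_J$, and it lies in $X_j$ but not in $H$. This contradicts (i).

Hence $X_J$ has a least normal subgroup $D_J$ not contained in $H$, and it is perfect. If $Q$ is as in (i), then $X_J=H(Q\cap X_J)$, so $D_J\le Q$.

(iii) By (ii), $D_{I\cup J}$ contains $D_I$ and $D_J$. Conversely, $\langle D_I,D_J\rangle$ is normal in $H\langle D_I,D_J\rangle=X_{I\cup J}$, so it contains $D_{I\cup J}$.

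(iv) Let $N_G(Q)$ lie in block $J\ne[n]$, and choose $j\notin J$. If $N_G(Q_0)$ lies in block $J_0$, then $X_{J_0}\le HQ_0\le HQ$ by (i). Thus $j\notin J_0$, and $N_G(Q_0)\le X_{J_0\cup j}=\langle Q_0,X_j\rangle$. ∎

By (ii), a cube of rank at least two is not a solvable lattice. Also, the image of $D_J$ is the unique minimal normal subgroup of $X_J/C_J$, and it is nonabelian.

## 3 Subdirect type and product type

Let $[H,G]$ be a cube of rank $n\ge3$, and factor out the core of $H$. Then $M=D_{[n]}=T_1\times\dots\times T_k$ is a product of nonabelian simple groups permuted transitively by $H$. The map $K\mapsto K\cap M$ identifies $[H,G]$ with the lattice of $H$-invariant subgroups of $M$ containing $H\cap M$.

Let $R_i(K)$ be the projection of $K\cap M$ to $T_i$, and put $\widehat K=H\prod_iR_i(K)$. Call $K$ *subdirect* if $R_1(K)=T_1$, and *closed* if $K=\widehat K$. The closed subgroups form a sublattice. The arguments in this section are close to those of [17] and [15, §2].

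**Lemma 3.1.** *One of the following holds.*

- *Subdirect type: every $K>H$ is subdirect, and $k>1$.*
- *Product type: no $K<G$ is subdirect, every $Y_I$ is closed, and $X_I$ is closed for $|I|\ge2$.*

*Proof.* If no $K<G$ is subdirect, then $K<G$ implies $\widehat K<G$. So the coatoms are closed. Hence so are their meets $Y_I$, and the joins $X_I=\bigvee_{i\in I}Y_i$ for $|I|\ge2$.

Otherwise some coatom $Y_J$ is subdirect. By (A1), $Y_J\cap M$ is a product of strips of equal length at least two, so $Y_J\cap T_1=1$. Consequently, if $K>H$ is not subdirect, then $\widehat K\ne G$ and $\widehat K\not\le Y_J$. It follows that $X_J$ is subdirect, since all its overgroups other than $G$ lie in $Y_J$.

Suppose $H<K\le Y_J$ and $K$ is not subdirect. Then $\widehat K$ lies below another coatom, so $\widehat K\cap Y_J\le X_J$. The projection of $K\cap M$ to one strip of $Y_J\cap M$ is nontrivial and lies in $\widehat K\cap Y_J$. But every strip of $X_J\cap M$ links at least two strips of $Y_J\cap M$, a contradiction.

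Thus $X_j$ is subdirect for all $j\in J$. Every coatom contains one of these groups, so the argument applies to every coatom. ∎

In product type, put $T=T_1$, and let $\overline K\le\operatorname{Aut}(T)$ be the group induced by $N_K(T)$. Then $\overline K=\overline H R_1(K)$, and $K\mapsto\overline K$ preserves joins.

**Lemma 3.2.** *In product type, $K\mapsto\overline K$ maps the lattice of closed subgroups isomorphically onto $[\overline H,\overline G]$, with $\overline K\cap T=R_1(K)$. Hence $[\overline{Y_1},\overline G]$ is a cube of rank $n-1$ in an almost simple group, and its bottom is core-free. Its inner blocks are $[\overline{X_I},\overline{Y_I}]$ for $\{1\}\subsetneq I\subsetneq[n]$.*

*Proof.* Closed subgroups correspond to the $\overline H$-invariant subgroups of $T$ containing $R_1(H)$. It therefore suffices to show that $\overline H\cap T\le R_1(H)$.

For a coatom $Y$, the group $R_1(Y)\neq1$ is a maximal proper $\overline H$-invariant subgroup of $T$. It is therefore self-normalizing, and so it contains $\overline H\cap T$. Now intersect over all coatoms. ∎

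## 4 Cubes in almost simple groups

In this section $G$ is almost simple with socle $T$, the subgroup $H$ is core-free, and $[H,G]$ is a cube of sufficiently large rank $n$. Thus $D_{[n]}=T$.

For a nonabelian simple group $S$, let $d(S)$ be the least degree of a nontrivial projective representation over any field. Fix a sufficiently big absolute constant, and call $S$ *large* if $d(S)$ exceeds it.

If $T$ is large, then either $T=\operatorname{Alt}(\Delta)$, or $T=\Omega/Z(\Omega)$ with $\Omega$ one of $SL(V)$, $SU(V)$, $Sp(V)$, $\Omega(V)$. Here $V$ is a vector space over a finite field $\mathbb F$ of characteristic $p$. Odd-dimensional orthogonal groups in characteristic two are regarded as symplectic.

**Proposition 4.1.** *If $T$ is large, there is a set $I$ of bounded size such that:*

*(a) every nontrivial subgroup of $T$ normalized by $X_I$ contains $D_I$;*

*(b) for every $J\supseteq I$, the group $D_J$ is simple, and is transitive on $\Delta$ or absolutely irreducible on $V$.*

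We prove this through a series of claims, starting from any $I$ of size two. The words "we may assume" mean that the statement holds after boundedly many indices are added to $I$. We write $I+j$ for $I\cup\{j\}$.

Two remarks are used repeatedly. First, an object not fixed by $G$ is moved by some $X_j$. Second, Lemma 2.2(ii) gives:

$(*)$ *$D_I$ is not contained in a join of $X_I$-invariant subgroups none of which contains $D_I$.*

### 4.1 Alternating groups

**Claim 1.** *If $T=\operatorname{Alt}(\Delta)$, we may assume that $X_I$ is primitive, and that $D_I$ is transitive with trivial centralizer in $\operatorname{Sym}(\Delta)$.*

*Proof.* Suppose the fixed point set $\Phi$ of $D_I$ is nonempty, and let $j$ be an index for $Q=\operatorname{Alt}(\Delta\setminus\Phi)$. The fixed point set of $D_{I+j}$ is a subset of $\Phi$ preserved by $Q$ and $X_j$. It is therefore preserved by $N_G(Q)$, which is transitive on $\Phi$. It is not $\Phi$, because $X_j$ does not normalize $Q$.

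So we may assume $\Phi=\emptyset$. Then $X_I$ is transitive, by $(*)$ applied to the projections of $D_I$ to the orbits of $X_I$.

If $D_I$ is intransitive, let $Q$ be the subgroup of $T$ preserving each of its orbits. Since $N_G(Q)$ induces the symmetric group on these orbits, the same argument shows that some $D_{I+j}$ is transitive. So we may assume that $D_I$ is transitive.

Let $\Sigma,\Sigma'$ be nontrivial systems of imprimitivity for $X_I$. The subgroup of $T$ preserving every part of $\Sigma$ is intransitive. It therefore lies in $H$ and preserves $\Sigma'$. It contains all 3-cycles within parts of $\Sigma$. If the parts have size two, it contains all double transpositions on two parts. In either case, preserving $\Sigma'$ forces $\Sigma$ to refine $\Sigma'$. By symmetry $\Sigma=\Sigma'$, so one more index makes $X_I$ primitive.

A further index makes $D_I$ nonregular. A nontrivial nonregular normal subgroup of a primitive group has trivial centralizer. ∎

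### 4.2 Classical groups

Let $\mathcal E=\operatorname{End}_{\mathbb F}(V)$, with adjoint involution $*$. For $SL(V)$, ignore all conditions involving $*$, and read "invertible map" for "isometry". By (A3), $G$ acts on the idempotents and subalgebras of $\mathcal E$. A *decomposition* is a set of nonzero, pairwise orthogonal, self-adjoint idempotents with sum $1$.

For $D\le T$, let $\mathcal A(D)$ be the span of its preimage in $\Omega$. Let $\widetilde D_J$ be the derived group of the preimage of $D_J$, and let $\mathcal Z_J$ be its centralizer in $\mathcal E$.

**Claim 2.** *We may assume that $\mathcal A(D)$ is semisimple for every $D\le T$ normalized by $X_I$.*

*Proof.* Suppose $X_I$ normalizes a nontrivial $p$-subgroup of $T$. By (A3) it normalizes a proper parabolic subgroup, so it lies in a coatom $Y$ for which $P=Y\cap T$ is parabolic.

There is at most one such coatom above $X_I$. Indeed, suppose $Y'$ is another, with $P'=Y'\cap T$. Lemma 2.2(ii) gives $O_p(P)\le H$, so $P\cap P'=(P\cap P')O_p(P)$ is parabolic. Then $[Y\cap Y',G]$ is distributive, although it is a cube of rank two. After adding an index, therefore, $X_I$ normalizes no nontrivial $p$-subgroup. If $V$ has a form, $X_I$ then fixes no nonzero totally singular subspace.

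Suppose $V$ is orthogonal, $p=2$, and $X_I$ fixes distinct nonsingular points $\langle v\rangle$ and $\langle w\rangle$. The product of the two reflections gives an element of $T$ centralizing $X_I$, and hence lying in $H$. It fixes $\langle v\rangle$, so $v\perp w$. Then $\langle v,w\rangle$ has a unique singular point, which $X_I$ fixes, a contradiction. So we may assume that $X_I$ fixes no nonsingular point.

Now suppose $\mathcal A(D)$ is not semisimple, and let $\mathcal N$ be the last nonzero power of its radical. In the linear case, $1+\mathcal N$ is an invariant $p$-subgroup. Otherwise $\mathcal NV$ is invariant and totally isotropic. It then contains a nonzero invariant totally singular subspace, or is a nonsingular point in characteristic two. All these possibilities have been excluded. ∎

**Claim 3.** *We may assume that $\widetilde D_I$ fixes no nonzero vector, and that $X_I$ is transitive on every decomposition it preserves.*

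*Proof.* Write $V=V_0\oplus V_1$, where $V_0$ is the fixed space and $V_1=[V,\widetilde D_I]$. If there is a form, this sum is orthogonal. Suppose $V_0\ne0$. Let $Q$ be the image in $T$ of the group fixing $V_0$ pointwise and preserving $V_1$, and let $j$ be an index for $Q$.

The projection onto the fixed space of $\widetilde D_{I+j}$ is fixed by $Q$ and $X_j$, hence by $N_G(Q)$. Its image is a proper subspace of $V_0$. If $\dim V_0\ge7$, this image is zero, since the quasisimple classical group of $V_0$ normalizes $Q$ and is irreducible on $V_0$. Thus at most six steps give $V_0=0$.

If $X_I$ fixes a self-adjoint idempotent $e\ne0,1$, then the projections of $\widetilde D_I$ to $eV$ and $(1-e)V$ are perfect groups of isometries. They lie in $\Omega$, and their images in $T$ contradict $(*)$. ∎

When $p=2$, two $\widetilde D_I$-invariant quadratic forms with the same polarization now coincide, because their difference is the square of an invariant linear form.

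**Claim 4.** *We may assume that $V$ has length at most $48$ as a $\widetilde D_I$-module.*

*Proof.* For $J\supseteq I$, the minimal central self-adjoint idempotents of the semisimple algebra $\mathcal Z_J$ form a decomposition $\Sigma_J$. By Claim 3, all simple factors of $\mathcal Z_J$ are matrix algebras of the same degree $m_J$. This number does not increase with $J$.

Put $E_J=C_T(D_J)^{(\infty)}$. The isometries in $\mathcal Z_J$ form a direct product indexed by $\Sigma_J$. Each factor is a general linear group of degree $m_J$, or the isometry group of a nondegenerate reflexive form of dimension $m_J$. (Any quadratic form on $V$ is preserved automatically, by the preceding remark.) So if $m_J\ge7$, then $E_J$ modulo its solvable radical is a nontrivial product of simple groups permuted transitively by $X_I$.

We have $E_I\le H$ by Lemma 2.2(ii). Hence $m_{I+j}\ge7$ makes $E_{I+j}$ a nontrivial perfect $X_I$-invariant normal subgroup of $E_I$, and so $E_{I+j}=E_I$. This cannot hold for all $j$, since $E_I$ would be normal in $G$. We may therefore assume $m_I\le6$.

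Suppose $|\Sigma_I|\ge5$. Let $Q$ be the subgroup of $T$ fixing each member of $\Sigma_I$, let $j$ be an index for $Q$, and put $J=I+j$. The members of $\Sigma_I$ and $\Sigma_J$ commute, so their nonzero products form a decomposition $\Sigma$. The subgroup $Q_0$ of $T$ fixing each member of $\Sigma$ satisfies $D_I\le Q_0\le Q$. Both $Q_0$ and $X_j$ preserve $\Sigma_J$. By Lemma 2.2(iv), so does the whole stabilizer of $\Sigma$.

We have $\Sigma\ne\Sigma_J$, since otherwise $D_J\le Q$ and $X_J$ would normalize $Q$. By transitivity, every member of $\Sigma_J$ is then a sum of at least two members of $\Sigma$.

The summands of $V$ given by $\Sigma$ have at most two isometry types. If $|\Sigma_J|\ge5$, three isometric summands lie under three different members of $\Sigma_J$. A 3-cycle of these summands is a commutator of isometries, so it lies in $\Omega$. It preserves $\Sigma$ but not $\Sigma_J$, a contradiction. Thus $|\Sigma_J|\le4$, and the length is at most $4\cdot2\cdot6$. ∎

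**Claim 5.** *We may assume that $D_I$ is absolutely irreducible. In particular, $C_T(D_I)=1$.*

*Proof.* Let $\ell_J$ be the length of $V$ as a $\widetilde D_J$-module, and let $s_J$ be the number of its homogeneous components. As $J$ grows, $\ell_J$ does not increase, and while $\ell_J$ is constant, $s_J$ does not decrease. By Claim 4, we may assume that neither changes when at most five indices are added to $I$.

The homogeneous components for $\widetilde D_I$ are then invariant under every $\widetilde D_{I+j}$, so $s_I=1$. For $J\supseteq I$ with $|J\setminus I|\le5$, we get $\mathcal Z_J=M_\ell(\mathbb K_J)$, where $\ell=\ell_I$ and $\mathbb F\subseteq\mathbb K_J\subseteq\mathbb K_I$ are fields. Write $\mathbb K(r)$ for the subfield of $\mathbb K_I$ of degree $r$ over $\mathbb F$.

Suppose $[\mathbb K_I:\mathbb F]$ has at least six prime divisors, and choose two odd ones, $r$ and $s$. Then $V$ has dimension at least $210$ over $\mathbb K(rs)$. By (A3), the stabilizers $G_r,G_s\ge H$ of $\mathbb K(r),\mathbb K(s)$ are distinct coatoms.

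Now apply (A3) over $\mathbb K(r)$. The stabilizer of $\mathbb K(rs)$ in the classical group $G_r^{(\infty)}$ is maximal, and the conjugacy statement gives $G_r=G_r^{(\infty)}(G_r\cap G_s)$. Hence $G_r\cap G_s$ is maximal in $G_r$, which is impossible in a cube.

So there are at most five prime divisors. For each such prime $r$, add an index $j$ for which $\widetilde D_{I+j}$ does not centralize $\mathbb K(r)$. We obtain $J$ with $\mathbb K_J=\mathbb F$, so $\dim\mathcal Z_J\le48^2$. Since $\bigcap_j\mathcal Z_{J+j}=\mathbb F$, boundedly many further indices reduce the centralizer to $\mathbb F$. ∎

### 4.3 Factorizations

We now treat the two cases together. A *factorization* is one of the following:

- an identification $\Delta=\Delta_1\times\dots\times\Delta_k$ with $|\Delta_i|>1$, regarded as a set of coordinate partitions;
- an identification $V=W_1\otimes\dots\otimes W_k$ with $\dim W_i>1$, regarded as a set of subalgebras $\operatorname{End}(W_i)$, each required to be $*$-invariant.

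It is *trivial* if $k=1$. It is *admissible* if $X_I$ preserves it and $D_I$ fixes every factor. A factorization counts as a coarsening of itself.

**Lemma 4.2.** *Suppose $D_I$ is transitive or absolutely irreducible, and $\tau$ is a nontrivial admissible factorization. Then $X_I$ is transitive on its factors, and some $X_j$ preserves no nontrivial coarsening of $\tau$.*

*Proof.* A sesquilinear form on $V$ is a tensor product of forms on the $W_i$, preserved by the perfect groups that $D_I$ induces. Bilinear forms on the $W_i$ are alternating when $p=2$, by irreducibility. In that case any quadratic form on $V$ is, by uniqueness, the standard one vanishing on pure tensors.

Thus in all cases the groups induced by $D_I$ on the factors lie in $T$, and $(*)$ gives transitivity. The factors are therefore sets of the same size, or similar spaces. After identifying them we can permute them freely, so the stabilizer of $\tau$ in $T$ induces at least $A_k$ on them.

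Let $Q$ be the subgroup of $T$ fixing every factor, and let $j$ be an index for $Q$. A coarsening preserved by $X_j$ is preserved by $N_G(Q)$, so it is trivial or equal to $\tau$. The latter is impossible because $X_j$ does not normalize $Q$. ∎

**Claim 6.** *We may assume that (a) holds.*

*Proof.* Let $F_J$ be the generalized Fitting subgroup of $X_J\cap T$. Suppose $F_J\not\le H$ for some $J\supseteq I$. Then $D_J\le F_J$, so $D_J$ is a product of components. It has trivial center, and by $(*)$ it is minimal normal in $X_J$. A normal subgroup of $X_J$ inside $H\cap T$ therefore centralizes $D_J$ and is trivial. This gives (a) for $J$.

So suppose that $F_J\le H$ for all $J\supseteq I$ up to a suitable bounded size. For such $J\subseteq J'$ we have $F_{J'}\le F_J$. Since $F_{J'}$ contains its centralizer in $X_{J'}\cap T$, the groups $F_J$ and $F_{J'}$ have the same components, and $Z(F_J)\le Z(F_{J'})$. The product of the components is normalized by every $X_{I+j}$, so it is trivial. Thus the groups $A_J=Z(F_J)$ are nontrivial and increase with $J$.

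We show that we may assume $A_I=A_{I+j}$ for all $j$. This makes $A_I$ normal in $G$, a contradiction. In the alternating case it is immediate, because every $A_J$ is regular.

In the classical case, let $\Sigma$ be the set of minimal central self-adjoint idempotents of $\mathcal A(A_J)$. Suppose $|\Sigma|>1$. Then $\dim eV\le6$ for $e\in\Sigma$. Otherwise the product of the quasisimple classical groups of the spaces $eV$, being reducible, would lie in $H$ and supply components of $X_I\cap T$. By transitivity on $\Sigma$, there are boundedly many possible values of $\dim\mathcal A(A_J)/\dim V$.

Suppose $|\Sigma|=1$. The center of $\mathcal A(A_J)$ is then a field or a product of two fields, so its automorphism group is solvable. Hence $\widetilde D_I$ centralizes it, and it equals $\mathbb F$. If $\mathcal A(A_J)\ne\mathcal E$, this algebra and its centralizer form an admissible factorization on which $X_I$ is intransitive. So $\mathcal A(A_J)=\mathcal E$, by Lemma 4.2.

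We may therefore assume $\mathcal A(A_I)=\mathcal A(A_{I+j})$ for all $j$. This algebra is $G$-invariant, so $|\Sigma|=1$ and the algebra is $\mathcal E$. An abelian absolutely irreducible subgroup of $PGL(V)$ has order $(\dim V)^2$. Hence $A_I=A_{I+j}$ for all $j$. ∎

Every $K\ge X_I$ now has a unique minimal normal subgroup $M_K$ inside $T$. It contains $D_I$, and $M_{X_J}=D_J$.

Let $\tau(K)$ be the finest factorization for which $M_K$ is the direct product of groups acting on the individual factors. In the classical case it has one factor for each simple factor of $M_K$. The same holds in the alternating case, by (A2), unless $K$ is of diagonal type. In diagonal type it has one factor for each strip of the point stabilizer in $M_K$.

**Claim 7.** *If $J\supseteq I$ and $|J\setminus I|\ge2$, then $[H,X_J]$ is of product type.*

*Proof.* Otherwise $X_I\cap D_J$ is a product of strips. It is minimal normal in $X_I$, so it equals $D_I$. Let $F$ be the strip through a simple factor $S_1$ of $D_J$, and put $P=N_{X_I}(F)$.

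By (A1), $[N_{X_I}(S_1),P]$ is dual to $[X_I,X_J]$, so it has a cube of rank two as an interval. Hence $P$ induces a nonsolvable transitive group on the factors linked by $F$. In particular there are at least five of them. By (A2), $P^{(\infty)}$ lies in $T$ and induces inner automorphisms on $F$. So some element of $P\cap T$ centralizes $F$ and takes $S_1$ to another such factor $S_2$.

In the classical case, the corresponding factors $W_1,W_2$ are equivalent projective $F$-modules. Then $W_1\otimes W_2$ is reducible, and hence so is $D_I$. In the alternating case, outside diagonal type, $\Delta_1$ and $\Delta_2$ are isomorphic $F$-sets, so $D_I$ is intransitive. In diagonal type, $|\Delta|\ge|D_J|^{1/2}>|D_I|$. Each case is a contradiction. ∎

*Proof of Proposition 4.1.* By Claim 7, we may assume that $[H,X_J]$ is of product type for all $J\supseteq I$. Let $I\subseteq J\subsetneq J'$. By Lemma 3.1, $X_J\cap D_{J'}$ is the product of its projections. So each simple factor of $D_J$ lies in a simple factor of $D_{J'}$, and $\tau(X_J)$ refines $\tau(X_{J'})$. By Lemma 4.2, we may assume that all these factorizations are trivial. This proves (b) in the classical case.

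In the alternating case, suppose $D_{J'}$ has $k>1$ simple factors. Then $X_J$ and $X_{J'}$ are both of simple diagonal type. Since $X_J$ is primitive on the simple factors of $D_J$, there are also $k$ of these. In both groups the simple factors have order $|\Delta|^{1/(k-1)}$. So $D_J=D_{J'}$, which is false. One more index therefore gives (b). ∎

## 5 Arithmetic intervals

Call an interval of subgroups *arithmetic* if:

- $K^{(\infty)}$ is nonabelian simple for every member $K$; and
- there is a homomorphism $e$ from the interval to a distributive lattice such that $e(K)=e(K')$ if and only if $K^{(\infty)}=K'^{(\infty)}$.

The main result of this section is the following.

**Theorem 5.1.** *There is a constant $c_0$ with the following property. Suppose $G$ is almost simple, $H$ is core-free, and $[H,G]$ is a cube of rank at least $c_0$. Then there is an inner block such that, for every chain $K_0\le\dots\le K_{c_0}$ in that block, some $[K_{i-1},K_i]$ is arithmetic.*

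### 5.1 Subfield subgroups

**Lemma 5.2.** *Let $[K_0,K_1]$ be an interval of subgroups, and let $K_1^{(\infty)}$ be embedded in an adjoint simple algebraic group $\mathbf S$ of characteristic $p$. Suppose that each $K^{(\infty)}$ is simple and equals $O^{p'}(\mathbf S^{F_K})$ for some Steinberg endomorphism $F_K$. Then $[K_0,K_1]$ is arithmetic.*

*Proof.* Put $F=F_{K_0}$ and $S_a=O^{p'}(\mathbf S^{F^a})$. By (A6), $F_K=F^{e(K)}$ for a positive integer $e(K)$, and $S_a\le S_b$ if and only if $a\mid b$. It follows that $e(K\cap K')=\gcd(e(K),e(K'))$.

The centralizer of $S_{e(K)}$ in $\operatorname{Aut}(K_1^{(\infty)})$ is generated by $F^{e(K)}$, again by (A6). Since $K$ normalizes this cyclic group, it normalizes each of its subgroups. So $K$ normalizes $S_a$ whenever $e(K)\mid a\mid e(K_1)$.

Take $a=\operatorname{lcm}(e(K),e(K'))$. Then $S_a$ is normal in the simple group $(K\vee K')^{(\infty)}$, so $e(K\vee K')=a$. ∎

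**Lemma 5.3.** *Theorem 5.1 holds when the socle $T$ is not large.*

*Proof.* If the rank of the cube is sufficiently large, then $T$ is of Lie type, of bounded rank, over a sufficiently large field. Let $\rho$ be the representation in (A7). Its degree is bounded, and the groups $D_J$ generate $T$. So for some $I$ of bounded size, $\rho(D_I)$ and $\rho(T)$ have the same linear span.

Then (A7) applies to $K\cap T$ for every $K\ge X_I$. After enlarging $I$ to exclude finitely many small groups, Lemma 5.2 shows that $[X_I,G]$ is arithmetic. ∎

### 5.2 Proof of Theorem 5.1

Let $T$ be large, and choose $I$ as in Proposition 4.1. For $J\supseteq I$, the group $X_J/C_J$ is almost simple, $X_J^{(\infty)}=D_J$, and $D_J\cap C_J=1$. It therefore suffices to prove the theorem for any subcube with top $X_J$, taken modulo $C_J$. By Lemma 5.3, we may assume that $D_I$ is large.

For $K\ge X_I$, let $S_K$ be a simple factor of $M_K$. If $K\le K'$, then $M_K\le M_{K'}$, so $S_K$ embeds in $S_{K'}$. In particular, all $S_K$ are large. We say that alternating groups have characteristic $0$.

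**Claim 8.** *Along any chain above $X_I$, the characteristic of $S_K$ changes at most four times.*

*Proof.* Start the chain at $X_I$, and let $d$ be the value of $d(S_K)$ after the first change. By (A4), $|D_I|\le2^{d^2}$. Of any two successive changes, at least one starts from a classical group. So four more changes would give, by (A4),
$$d(T)\ge2^{\,2^{d/5}/5}>2^{d^2}\ge|D_I|.$$
This is impossible, since $D_I$ is transitive on $\Delta$ or absolutely irreducible on $V$. ∎

Hence, among any five consecutive subcubes above $X_I$, one has constant characteristic. Pass to such a subcube of sufficiently large rank, and apply Proposition 4.1 again. We may now assume that every $S_K$ with $K\ge X_I$ has the characteristic of $T$.

**Claim 9.** *$T$ is not alternating.*

*Proof.* Suppose it is, and take $I\subset J\subsetneq[n]$ with $|J\setminus I|=6$. Then $D_I\cong A_l$ and $D_J\cong A_m$, with $m\ge l+6$. By transitivity, $D_J=D_IP$, where $P$ is the stabilizer in $D_J$ of a point of $\Delta$.

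Apply (A5). The factor containing $A_{m-k}$ must be $P$, so $D_I$ is $k$-homogeneous of degree $m$. If $k=1$, then $|\Delta|=m$ and $D_J=T$, which is false. If $k\ge2$, then $m=l$, which is also false. ∎

So $T$ is classical. Put $\overline V=V\otimes\overline{\mathbb F}$. Let $\sigma$ be the Steinberg endomorphism defining $T$, acting on subalgebras of $\operatorname{End}(\overline V)$. Elements of $G$ extend to act on these subalgebras, commuting with $\sigma$.

By (A8), $\overline V$ has a unique finest tensor factorization $\Theta$ whose factors are fixed by $D_I$. It is preserved by $X_I$ and $\sigma$. If $V$ has a bilinear form, then $*$ also permutes $\Theta$. It fixes every factor, since $W\otimes W^*$ is reducible for $\dim W>1$. So in all cases the orbits of $\sigma$ on $\Theta$ give an admissible factorization $\tau$ of $V$.

Every factorization of $V$ whose factors are fixed by $D_I$ is a coarsening of $\tau$. By Lemma 4.2, after adding an index and redefining $\Theta$, we may assume that $\sigma$ is transitive on $\Theta$ and that every $\tau(K)$ is trivial. In particular, $K^{(\infty)}=M_K=S_K$ is simple for all $K\ge X_I$.

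For each divisor $t$ of $|\Theta|$, there is a unique $\sigma$-invariant coarsening $\Theta_t$ with $t$ factors. The finest factorization for $S_K$ is one of these, say $\Theta_{t(K)}$. If $K\le K'$, then $t(K')\mid t(K)$.

**Claim 10.** *There is an inner block above $X_I$ in which $t(K)$ changes at most twice along any chain.*

*Proof.* Let $G_t\geq X_I$ be the stabilizer of $\Theta_t$. For $K\ge X_I$, we have $K\le G_t$ if and only if $t\mid t(K)$. This is because the permutations commuting with a full cycle are its powers.

The subgroup of the ambient algebraic group fixing all factors of $\Theta_t$ contains the product of their full classical groups, and $\sigma$ permutes these groups transitively. So $G_t$ contains a simple classical group whose natural module is a factor of $\Theta_t$. Natural modules of large groups are tensor indecomposable, so $t(G_t)=t$.

Choose distinct $J,J'\supseteq I$ of size $n-1$. If $t(X_J)=1$ or $t(X_{J'})=1$, we are done. Otherwise choose primes $r\mid t(X_J)$ and $s\mid t(X_{J'})$. Then $G_r$ lies in block $J$ and $G_s$ lies in block $J'$. Hence $r\ne s$ and $G_{rs}=G_r\cap G_s\le X_J$. Therefore $t(X_J)\mid rs$, and block $J$ has the required property. ∎

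Consider a chain in this block on which $t(K)=t$ is constant. All the groups $S_K$ act irreducibly and tensor indecomposably on one factor $W$ of $\Theta_t$. Let $\mathbf S_K$ be the corresponding simply connected algebraic groups.

Proper parabolic subgroups are reducible on $W$. So by (A9), the inclusions between successive groups $S_K$ lift to morphisms between the $\mathbf S_K$. We obtain a chain of closed connected groups, all irreducible on $W$. For each of them, $W$ is a Frobenius twist of a restricted module.

The exceptional modules in (A10) can have dimension $\dim W$ for only boundedly many root systems. Applying (A10) to the largest remaining group shows that the root system changes boundedly often along the chain.

Thus every sufficiently long chain in the block has consecutive terms $K_{i-1}\le K_i$ with the same value of $t$ and the same root system. For $K\in[K_{i-1},K_i]$, comparing dimensions shows that the morphism $\mathbf S_K\to\mathbf S_{K_i}$ is an isogeny. It induces a bijection of adjoint groups, which transports the Steinberg endomorphism defining $S_K$. By Lemma 5.2, $[K_{i-1},K_i]$ is arithmetic. ∎

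### 5.3 Rich cubes

**Corollary 5.4.** *If $[H,G]$ is a $c_0$-rich cube of rank greater than $c_0$, then it is of subdirect type.*

*Proof.* Suppose it is of product type, and use the notation of Section 3. Apply Theorem 5.1 to the cube in Lemma 3.2, obtaining a block $[\overline{X_J},\overline{Y_J}]$. By richness, $[X_J,Y_J]$ has a subinterval $[U,U']$ that contains a heavy pentagon and for which $[\overline U,\overline{U'}]$ is arithmetic. Let $e$ be the associated homomorphism.

For $K\in[U,U']$, put $S_K=\overline K^{(\infty)}$. The group $K\cap T_1$ is normal in $\overline K$. It contains the nontrivial perfect group $\overline{X_J}^{(\infty)}$, because $X_J$ is closed. Hence it contains $S_K$.

It follows that $\overline{K\cap K'}$ contains $S_K\cap S_{K'}$, so
$$\overline{K\cap K'}^{\,(\infty)}=(\overline K\cap\overline{K'})^{(\infty)}.$$
Thus $K\mapsto e(\overline K)$ preserves meets as well as joins.

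A homomorphism to a distributive lattice identifies the comparable pair $A<B$ of the heavy pentagon. So $S_A=S_B$. The product $S$ of the $H$-conjugates of this group is normal in $B$ and lies in $A$. Moreover, $(B\cap M)/S$ is solvable and $B=A(B\cap M)$. Hence $[A,B]$ is a solvable lattice, a contradiction. ∎

## 6 Twisted wreath products

We now prove Theorem 2.1, with $c=\max(9,c_0+2)$. By passing to a subcube, it suffices to treat rank $n=c$.

Suppose $[H,G]$ is a $c$-rich cube of rank $n$, with $|G|$ least among all such examples. Then $H$ is core-free, and the cube is of subdirect type by Corollary 5.4. Put $N=N_H(T_1)$, and let $\varphi:N\to\operatorname{Aut}(T_1)$ be the conjugation action.

If $H$ is subdirect, then by (A1) the dual cube is an interval in the subgroup lattice of $H$, contrary to minimality. So $H$ is not subdirect. Neither is $\widehat H$, so $H=\widehat H$. A proper subdirect member of $[H,G]$ meets $T_1$ trivially, and therefore $H\cap M=1$.

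Every nontrivial $H$-invariant subgroup of $M$ is now subdirect. Hence $T_1$ has no proper nontrivial $\varphi(N)$-invariant subgroup, and (A2) gives
$$\varphi(N)\ge\operatorname{Inn}(T_1).\tag{6.1}$$

By (A1), the extensions of $\varphi$ to subgroups of $H$ form a $c$-rich cube with its top removed. We now change notation. For $J\subsetneq[n]$, let $\psi_J:X_J\to\operatorname{Aut}(T_1)$ be the least extension in block $J$. Then $[N,X_J]$ is a $c$-rich cube of rank $|J|$. Let $D_J$ and $C_J$ be its subgroups as in Section 2.2, and put $E_J=D_J\cap C_J$.

Let $\mathcal J$ be the family of sets $J\supseteq\{1,2\}$ with $|J|\le5$. These sets cover $[n]$, so the maps $\psi_J$, $J\in\mathcal J$, have no common extension. We shall construct one.

First,
$$D_J\le\ker\psi_J.\tag{6.2}$$
Otherwise $\ker\psi_J\le N$, by Lemma 2.2(ii). Then (6.1) puts the whole preimage of $\operatorname{Inn}(T_1)$ in $N$. That preimage contains $D_J$, since $\operatorname{Out}(T_1)$ is solvable. This contradicts $D_J\not\le N$.

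Put $D=\langle D_J:J\in\mathcal J\rangle$ and $E=\langle E_J:J\in\mathcal J\rangle$. Both are normalized by $N$, and $E\le\ker\varphi$ by (6.2).

**Claim 11.** *$E$ is normal in $D$. The image $\Gamma_J$ of $D_J$ in $\Gamma=D/E$ is a direct power of a nonabelian simple group. If $J_1\subseteq J_2$ are in $\mathcal J$, then $\Gamma_{J_1}$ is subdirect in $\Gamma_{J_2}$.*

*Proof.* Let $J\in\mathcal J$, and let $J'\supseteq J$ have size $n-1$. By Corollary 5.4, $[N,X_{J'}]$ is of subdirect type. So $X_J/C_{J'}$ meets the socle of $X_{J'}/C_{J'}$ in a product of strips. This product is minimal normal in $X_J/C_{J'}$, so it is the image of $D_J$. Since $D_J\cap C_{J'}\le E_J<D_J$, we get $E_J=D_J\cap C_{J'}$.

Any two sets $J_1,J_2\in\mathcal J$ lie in a common $J'$, because $n\ge9$. As $E_{J_1}\le N$ normalizes $D_{J_2}$, we have the commutator inclusion
$$[E_{J_1},D_{J_2}]\le C_{J'}\cap D_{J_2}=E_{J_2}.$$
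Thus $E$ is normal in $ND$. It lies in $N$, hence in every $C_J$ with $J\in\mathcal J$, so $E\cap D_J=E_J$. The remaining assertions can now be read off in the socle of $X_{J'}/C_{J'}$. ∎

**Claim 12.** *$\Gamma/Z(\Gamma)$ is a direct product of nonabelian simple groups, and the image of $\Gamma_{\{1,2\}}$ is subdirect in it.*

*Proof.* Fix $i\ge3$, and let $F$ range over the simple factors of $\Gamma_{\{1,2,i\}}$. For $i\in J\in\mathcal J$, let $F^J$ be the normal closure of $F$ in $\Gamma_J$. By Claim 11, $\Gamma_J$ is the direct product of the groups $F^J$. Each $F^J$ increases with $J$. Put
$$U(F)=\langle F^J: i\in J\in\mathcal J,\ |J|\le4\rangle.$$
The union of two such sets $J$ belongs to $\mathcal J$. Hence $U(F)$ and $U(F')$ commute when $F\ne F'$. By Lemma 2.2(iii), these groups generate $\Gamma$.

Since $\Gamma$ is perfect, $\Gamma/Z(\Gamma)$ has trivial center. It is therefore the direct product of the images of the $U(F)$. It also has a unique decomposition into directly indecomposable factors, which refines every direct decomposition.

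Let $R$ be one of these indecomposable factors. It lies in the image of one $U(F)$, and the other simple factors of $\Gamma_{\{1,2,i\}}$ project trivially to $R$. Since $\Gamma_{\{1,2\}}$ projects onto $F$, the groups $F$, $\Gamma_{\{1,2,i\}}$ and $\Gamma_{\{1,2\}}$ have the same projection to $R$.

This holds for every $i$, and the groups $\Gamma_{\{1,2,i\}}$ generate $\Gamma$. So that common projection is $R$, and $R$ is simple. ∎

A subdirect subgroup of a product of nonabelian simple groups is self-normalizing. Since $N$ normalizes $D_{\{1,2\}}$, Claim 12 gives $(N\cap D)/E\le\Gamma_{\{1,2\}}Z(\Gamma)$. Passing to derived groups and using (6.2),
$$(N\cap D)'\le N\cap D_{\{1,2\}}E=(N\cap D_{\{1,2\}})E\le\ker\varphi.$$
Thus $\varphi(N\cap D)$ is an abelian normal subgroup of $\varphi(N)$. By (6.1) it is trivial.

So $\varphi$ extends to a homomorphism on $ND$ that is trivial on $D$. By (6.2), this homomorphism agrees with $\psi_J$ on $X_J=ND_J$ for every $J\in\mathcal J$. This contradiction proves Theorem 2.1. ∎

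## 7 Proofs of the main theorems

*Proof of Theorem 1.1.* By Day's theorem [5], a lattice obtained from the one-element lattice by repeatedly doubling intervals is a bounded homomorphic image of a free lattice. It therefore has as many join irreducible elements as its congruence lattice [8, Chapter II]. By [19], it is representable.

The lattice $B_n$ is obtained in this way. If $P$ and $Q$ are, then so is $P\circ Q$: start with $P$, and at each point in turn perform the doublings that build $Q$. Hence $B_n\circ B_n\circ B_n\circ B_n$ is representable.

This lattice has an interval that is a cube of rank $n$, with inner blocks isomorphic to $B_n\circ B_n\circ B_n$. Each inner block is self-dual and contains $\lfloor n/2\rfloor$ consecutive cubes of rank two. In each of these, $x_1<y_1$ and $x_2$ form a pentagon with $[x_1,y_1]\cong B_n\circ B_n$. That interval itself has a cube of rank two as an interval, so it is not solvable, and the pentagon is heavy.

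For $n\ge2c$, the cube of rank $n$ is therefore $c$-rich, and Theorem 2.1 applies. ∎

For the second theorem, let $\Pi_m$ be the lattice of partitions of an $m$-element set, and let $\Pi_m^\partial$ be its dual.

**Lemma 7.1.** *The lattice $\Pi_5$ is not solvable.*

*Proof.* Suppose $\Pi_5\cong[K,KN]$ with $N$ solvable and normalized by $K$. Let $A$ be the last term of the derived series of $N$ not contained in $K$, and let $\mu\ne0$ be the partition corresponding to $KA$. The interval $[0,\mu]$ is modular, so the parts of $\mu$ have size at most three. Since $A$ is normal in $KN$, we have $[\mu\wedge z,z]\cong[\mu,\mu\vee z]$ for all $z$.

Choose distinct $a,b$ in one part of $\mu$, and distinct $a',b'$ outside it. Let $z$ have nontrivial parts $\{a,a'\}$ and $\{b,b'\}$. Then the first interval is $B_2$ and the second is $\Pi_2$ or $\Pi_3$, a contradiction. ∎

*Proof of Theorem 1.2.* Every finite lattice embeds in a finite partition lattice [20]. An interval of a partition lattice is a product of partition lattices. Since $\Pi_m$ is simple, such an interval has $\Pi_m$ as an interval whenever it has $\Pi_m$ as a sublattice.

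Stack $c$ pentagons, replace the interval between the comparable pair of each by $\Pi_5$, and embed the result in some $\Pi_m$. By Lemma 7.1, these pentagons are heavy in $\Pi_m$. So every lattice having both $\Pi_m$ and $\Pi_m^\partial$ as intervals is $c$-rich.

Take the cube of rank $c$ with all inner blocks isomorphic to $\Pi_m\times\Pi_m^\partial$. For large $r$ it embeds in both $\Pi_r$ and $\Pi_r^\partial$, and hence diagonally in $\Lambda=\Pi_r\times\Pi_r^\partial$. The union of the full intervals $[x_I,y_I]_\Lambda$ is a $c$-rich cube $L$. By Theorem 2.1, $L\notin\mathscr L_4$.

On the other hand, $\Lambda\in\mathscr L_4$. Indeed, $\Pi_r^\partial$ is the interval above the diagonal in $A_5^r$, and Kurzweil's construction represents its dual; see [6, §§2.2, 5.3]. All overgroups of the diagonal are self-normalizing. By Goursat's lemma, the direct product of the two representations therefore represents $\Lambda$.

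Start with $[x_\emptyset,x_{[c]}]_\Lambda\in\mathscr L_4$. For $i=1,\dots,c$ in turn, retain only the elements above $x_i$ or below $y_{[c]\setminus i}$. The result is $L$. So one of these steps leaves $\mathscr L_4$. ∎

## 8 Open questions

1. What is the smallest lattice in $\mathscr L_3\setminus\mathscr L_4$? Does Theorem 1.1 hold for $n=3$?
2. Can the fourth lexicographic power be replaced by the third or the second?
3. Is every representable lattice a homomorphic image of a group representable lattice? If so, Theorem 1.1 would show that $\mathscr L_4$ is not closed under homomorphic images, answering Question 1 of [6].

## Appendix: Group theory background

**(A1) Subdirect subgroups** [1, 2, 17]. Let $M=T_1\times\dots\times T_k$, with the $T_i$ nonabelian simple. A subdirect subgroup of $M$ is a direct product of *strips*, that is, full diagonal subgroups on disjoint sets of factors. It is self-normalizing.

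Suppose a group $A$ acts on $M$, transitively on the factors. If $U$ is an $A$-invariant subdirect subgroup and $F$ is its strip through $T_1$, then the action of $N_A(F)$ on $F\cong T_1$ extends the action of $N_A(T_1)$. This gives an order-reversing bijection from the set of such $U$ onto the set of all extensions of $N_A(T_1)\to\operatorname{Aut}(T_1)$ to subgroups of $A$.

**(A2) Automorphisms and primitive groups** [7, Chapter 4], [13]. If $T$ is nonabelian simple, then $\operatorname{Out}(T)$ is solvable. A subgroup of $\operatorname{Aut}(T)$ normalizing no proper nontrivial subgroup of $T$ contains $\operatorname{Inn}(T)$.

Suppose a primitive group has a unique minimal normal subgroup $M\cong S^k$, with $S$ nonabelian simple. A point stabilizer in $M$ is either the product of its projections, or a product of strips of equal length at least two (*diagonal type*). If there is only one strip (*simple diagonal type*), the degree is $|S|^{k-1}$ and the group is primitive on the $k$ factors.

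**(A3) Classical groups** [9, Chapters 2–3], [10]. Let $T$ be classical of dimension at least $13$. Its automorphisms are induced by semilinear automorphisms of $\mathcal E$ commuting with $*$, and in the linear case also by antiautomorphisms followed by inversion. The group $\Omega$ is the derived group of the isometry group.

A group of automorphisms normalizing a nontrivial $p$-subgroup of $T$ normalizes a proper parabolic subgroup (Borel–Tits). If $P$ and $P'$ are parabolic, so is $(P\cap P')O_p(P)$. The overgroups of a parabolic subgroup are parabolic and form a Boolean lattice.

Let $r$ be an odd prime dividing $\dim V$, with $(\dim V)/r\ge13$. The $*$-invariant extension fields of $\mathbb F$ of degree $r$ in $\mathcal E$ are conjugate under $\Omega$. The stabilizer of such a field is maximal in $\Omega$. The last term of its derived series is the classical group of the same kind over that field [10, §4.3 and Main Theorem].

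**(A4) Degrees** [11], [10, §§5.3–5.4]. For large groups, $d(A_m)\ge m-2$, and $d(S)$ is the natural dimension when $S$ is classical. A large classical group of dimension $N$ with field parameter $q$ has no nontrivial projective representation of degree less than $q^{N/4}$ in another characteristic.

Consequently, if $S\le S'$ are large and of different characteristics, then $|S|\le2^{d(S')^2}$. If moreover $S$ is classical, then $d(S')\ge2^{d(S)/5}$.

**(A5) Alternating groups** [14, Theorem D], [7]. Suppose $m$ is large and $A_m$ is the product of two proper subgroups. Then, for some $1\le k\le5$, one of them lies between $A_{m-k}$ and $S_{m-k}\times S_k$, and the other is $k$-homogeneous. For large $l$ and $2\le k\le5$, a faithful $k$-homogeneous action of $A_l$ has degree $l$.

**(A6) Steinberg endomorphisms** [9, §2.5]. Let $\mathbf S$ be an adjoint simple algebraic group over $\overline{\mathbb F}_p$, and let $F$ be a Steinberg endomorphism for which $S=O^{p'}(\mathbf S^F)$ is simple. Let $\mathbf A$ be the group of abstract automorphisms generated by the bijective endomorphisms of $\mathbf S$. Every automorphism of $S$ extends to an element of $\mathbf A$, and $C_{\mathbf A}(S)=\langle F\rangle$.

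**(A7) Larsen–Pink** [12, Theorem 0.5 and §3]. An adjoint simple algebraic group $\mathbf S$ has a representation $\rho$, of degree depending only on its root system, with the following property. If a finite subgroup $K$ has the same invariant subspaces as $\mathbf S$, then $(\mathbf S^F)'\le K\le\mathbf S^F$ for a Steinberg endomorphism $F$ with $(\mathbf S^F)'$ simple. Every group $(\mathbf S^F)'$ of sufficiently large order, in terms of the root system, satisfies this hypothesis.

**(A8) Tensor products** (Steinberg; see [10, §5.4] and [21, 1.6]). The irreducible modules in defining characteristic of a large classical group with field parameter $q$ are the restrictions of the $q$-restricted irreducible modules of its simply connected algebraic group. Each is uniquely a tensor product of distinct Frobenius twists of restricted modules.

A tensor product of two nontrivial restricted irreducible modules is irreducible only in types $B$ and $C$ with $p=2$, when one highest weight is supported on short roots and the other on long roots. Hence each nontrivial irreducible module has a unique finest tensor factorization, and every other tensor factorization is a coarsening of it.

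**(A9) Seitz–Testerman** [22, Theorem 1]. Let $\mathbf S$ and $\mathbf S'$ be simply connected simple classical algebraic groups of large rank in the same characteristic, and let $F$ be a Steinberg endomorphism of $\mathbf S$. A homomorphism $\mathbf S^F\to\mathbf S'$ whose image lies in no proper parabolic subgroup extends to a morphism $\mathbf S\to\mathbf S'$.

**(A10) Irreducible chains** [4, Theorem 8.1], building on [21]. Let $W$ be a nontrivial, restricted, tensor indecomposable irreducible module for a simple classical algebraic group. Suppose that, up to duality, $W$ is not the natural module, a spin module, or the second or third exterior power of the natural module in type $A$. Then chains of closed positive-dimensional subgroups irreducible on $W$ have bounded length.

## Bibliography

[1] M. Aschbacher. On intervals in subgroup lattices of finite groups. *J. Amer. Math. Soc.* 21 (2008), 809–830.

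[2] R. Baddeley and A. Lucchini. On representing finite lattices as intervals in subgroup lattices of finite groups. *J. Algebra* 196 (1997), 1–100.

[3] F. Börner. A remark on the finite lattice representation problem. *Contributions to General Algebra* 11 (1999), 5–38.

[4] T. Burness, C. Marion and D. Testerman. On irreducible subgroups of simple algebraic groups. *Math. Ann.* 367 (2017). arXiv:1412.3130.

[5] A. Day. Characterizations of finite lattices that are bounded-homomorphic images or sublattices of free lattices. *Canad. J. Math.* 31 (1979), 69–78.

[6] W. DeMeo. *Congruence Lattices of Finite Algebras.* PhD thesis, University of Hawai'i, 2012. arXiv:1204.4305.

[7] J. Dixon and B. Mortimer. *Permutation Groups.* Springer, 1996.

[8] R. Freese, J. Ježek and J. B. Nation. *Free Lattices.* American Mathematical Society, 1995.

[9] D. Gorenstein, R. Lyons and R. Solomon. *The Classification of the Finite Simple Groups, Number 3.* American Mathematical Society, 1998.

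[10] P. Kleidman and M. Liebeck. *The Subgroup Structure of the Finite Classical Groups.* Cambridge University Press, 1990.

[11] V. Landazuri and G. Seitz. On the minimal degrees of projective representations of the finite Chevalley groups. *J. Algebra* 32 (1974), 418–443.

[12] M. Larsen and R. Pink. Finite subgroups of algebraic groups. *J. Amer. Math. Soc.* 24 (2011), 1105–1158.

[13] M. Liebeck, C. Praeger and J. Saxl. On the O'Nan–Scott theorem for finite primitive permutation groups. *J. Austral. Math. Soc. Ser. A* 44 (1988), 389–396.

[14] M. Liebeck, C. Praeger and J. Saxl. The maximal factorizations of the finite simple groups and their automorphism groups. *Mem. Amer. Math. Soc.* 86 (1990), no. 432.

[15] OpenAI. A negative solution to the finite lattice representation problem. Preprint, September 2026. github.com/openai/math.

[16] OpenAI. Finite congruence lattices: characterization and undecidability. Preprint, September 2026. github.com/openai/math.

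[17] P. P. Pálfy. Subgroups of twisted wreath products. In *Groups St Andrews 2017 in Birmingham.* Cambridge University Press, 2019.

[18] P. P. Pálfy and P. Pudlák. Congruence lattices of finite algebras and intervals in subgroup lattices of finite groups. *Algebra Universalis* 11 (1980), 22–27.

[19] P. Pudlák and J. Tůma. Yeast graphs and fermentation of algebraic lattices. In *Lattice Theory (Szeged, 1974)*, 301–341. North-Holland, 1976.

[20] P. Pudlák and J. Tůma. Every finite lattice can be embedded in a finite partition lattice. *Algebra Universalis* 10 (1980), 74–95.

[21] G. Seitz. The maximal subgroups of classical algebraic groups. *Mem. Amer. Math. Soc.* 67 (1987), no. 365.

[22] G. Seitz and D. Testerman. Extending morphisms from finite to algebraic groups. *J. Algebra* 131 (1990), 559–574.

[23] J. Snow. A constructive approach to the finite congruence lattice representation problem. *Algebra Universalis* 43 (2000), 279–293.
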